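\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\x}{\mathbf{x}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\C}{\mathcal{C}}

\title{Rigidly Rotating Stars at the Mass-Shedding Limit}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The family of rigidly rotating gaseous stars that issues from a spherical star is continued up to the break-up speed, at which centrifugal force balances gravity on the equator. The critical star is a lens whose sharp edge has an angle strictly between $90^\circ$ and $120^\circ$. The result covers white dwarfs and all polytropes with $6/5<\gamma<3$. For pressure laws no stiffer than $\gamma=2$, it is further shown that neither bars nor rings branch off on the way. The proof combines degree theory for approximate problems, Whyburn's theorem on limits of continua, and a nodal property: convexity in the square of the distance from the axis.
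\end{abstract}

\maketitle

\section{Introduction}

In the most economical description, a \emph{rotating star} is a bounded mass of compressible inviscid fluid, held together by its own gravity and turning as a rigid body. Write $\x=(x,y,z)$ and $r=(x^2+y^2)^{1/2}$, and let the fluid turn about the $z$-axis with constant angular velocity $\Omega$. The Euler--Poisson equations for the density $\rho$ and the pressure $p(\rho)$ reduce to
\begin{equation}\label{E:EP}
\nabla p(\rho)=\rho\,\nabla\bigl(U+\tfrac12\Omega^2r^2\bigr),\qquad U(\x)=\int\frac{\rho(\x')}{|\x-\x'|}\,d\x'.
\end{equation}
The region $D=\{\rho>0\}$ is unknown. The standard pressure laws are the polytropes $p=\rho^\gamma$ and the white dwarf law \cite{Ch39}.

A star cannot spin arbitrarily fast. If it is axisymmetric with equatorial radius $R$, then the ratio
\begin{equation}\label{D:kappa}
\kappa=\frac{\Omega^2R}{|U_r(R,0)|}
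\end{equation}
of centrifugal force to gravity on the equator is at most $1$. A star with $\kappa=1$ is called \emph{critical}, or at the \emph{mass-shedding limit}. In Roche's model, where all the mass sits at the center, the critical surface is a lens with an edge of $120^\circ$. A homogeneous liquid behaves differently: the Maclaurin spheroids flatten to a disc, and the Jacobi ellipsoids branch off them \cite{Ch69}.

Jeans \cite{Jea19} argued in 1919 that a sufficiently compressible gas follows Roche's pattern. As it is spun up it should remain axisymmetric, develop a sharp equatorial edge, and shed matter there. Computations agree. James \cite{Jam64} found that shedding precedes the Jacobi bifurcation for $\gamma$ below about $2.24$, and Hachisu \cite{Hac86} followed axisymmetric sequences to the critical state for stiffer polytropes as well.

For rigid rotation, the rigorous existence theory has been confined to slow stars. Lichtenstein \cite{Lic33} perturbed the spherical star, and this approach was developed by Heilig \cite{Hei94}, Jang and Makino \cite{JM17}, and Strauss and Wu \cite{SW17}. Li \cite{Li91} proved, for prescribed mass, existence at small $\Omega$ and nonexistence at large $\Omega$. Chanillo and Li \cite{CL94} bounded the diameter. Caffarelli and Friedman \cite{CF80} and Chanillo and Weiss \cite{CW12} studied the singularities that the surface might have, without showing that any occur.

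Rapid rotation has been reached for other rotation laws, by the variational method of Auchmuty and Beals \cite{AB71} and by the global continuation of Strauss and Wu \cite{SW19,SW20}. The latter is the closest earlier work. It treats $6/5<\gamma<2$, $\gamma\ne4/3$, as well as white dwarfs, and yields continua along which the support or the density becomes unbounded. It prescribes either an angular velocity that decays at infinity or a distribution of angular momentum, so that rigid rotation is excluded. To my knowledge, no critical solution of \eqref{E:EP} has been constructed for any of these pressure laws.

\medskip
\noindent{\bf The main result.}
Theorem \ref{T:main} joins the spherical star to a critical star by a continuum of rigidly rotating stars, along which $\kappa$ takes every value in $[0,1]$. It requires only that the gas be no stiffer than some polytrope with $\gamma<3$, and that the spherical star have finite radius. Theorem \ref{T:edge} describes the edge. Theorem \ref{T:soft} shows, for gases no stiffer than $\gamma=2$, that the bar mode stays strictly stable all the way to shedding.

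The critical star plays the part of Stokes' wave of greatest height \cite{AFT82}. For the analogous question about rotating vortex patches, see \cite{HMW20,HTZ26}.

\medskip
\noindent{\bf Ideas of the proof.}
The scheme is the one that Hur \cite{Hur11} used for Stokes waves on deep water, with antecedents in \cite{AT81}. There, an unbounded domain puts the operator beyond the reach of degree theory. A term of size $\epsilon$ repairs this, and each approximate problem has a continuum of solutions with a fixed nodal pattern. A uniform estimate makes the \emph{solution set} compact, although the operator is not, and Whyburn's topology carries connectedness to the limit.

Here compactness is lost because the radius of the star is unknown and may be arbitrarily large. It is restored by a confining potential of size $\epsilon$. The operator is a variant of the self-consistent field iteration \cite{Hac86}. Invariant classes of profiles were used for a related fixed point problem by Huang and Tong \cite{HT25}.

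Two ingredients are new. The first is the nodal property: the enthalpy is \emph{convex as a function of $r^2$}. The Newtonian potential inherits this property (Lemma \ref{L:layer}), and the centrifugal potential, being linear in $r^2$, does not disturb it. It forbids dimples and rings, and it confines any zero of the effective surface gravity to the equator. The second is the bound on the radius (Lemma \ref{L:radius}), which rests on an inequality showing that a very large star would have a spherical core.

\section{Formulation and the main results}

This section fixes the hypotheses, states the theorems, and introduces the fixed point equation and its approximations.

\subsection{The enthalpy formulation}
Assume that $p\in C^1((0,\infty))$, that $p'>0$, and that the enthalpy $h(\rho)=\int_0^\rho p'(t)t^{-1}dt$ is finite. The structural hypothesis is
\begin{equation}\label{H1}
\rho^{1-\bar\gamma}p'(\rho)\ \text{ is nonincreasing, for some }\bar\gamma\in[2,3).
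\end{equation}
Let $f=h^{-1}$, extended by zero to negative arguments, and let $n=1/(\bar\gamma-1)\in(\frac12,1]$. Condition \eqref{H1} says that $h$ is a concave function of $\rho^{1/n}$. Hence $f^{1/n}$ is convex and $f$ is locally H\"older continuous. Where $f>0$, it is $C^1$ with $f'=\rho/p'(\rho)>0$.

Fix a central density $\rho_c>0$, and choose units in which $h(\rho_c)=1$. A \emph{star} is a pair $(\rho,\Omega)$ with $\Omega\ge0$ such that $\rho\geq0$ is continuous, compactly supported and even in $z$, $\rho(0)=\rho_c$, the set $D=\{\rho>0\}$ is connected, and
\begin{equation}\label{E:main}
\rho=f(u)\quad\text{in }D,\qquad\text{where}\quad u=U+\tfrac12\Omega^2r^2-\text{const}.
\end{equation}
This is the integrated form of \eqref{E:EP}. The function $u$ is defined on all of $\R^3$, and $\nabla u$ is the effective gravity. Since $u\in C^1$ vanishes on $\partial D$, the density is H\"older continuous, and so $u\in C^2(\R^3)$. The set $D$ is a component of $\{u>0\}$.

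Write $M=\int\rho$ and $R=\sup_D|\x|$. The distance between two stars is $\|\rho-\tilde\rho\|_\infty+|\Omega-\tilde\Omega|+|R-\tilde R|$. The second hypothesis is that the spherical star exists:
\begin{equation}\label{H2}
\text{the radial solution of $-\Delta u_0=4\pi f(u_0)$, $u_0(0)=1$, has a first zero $R_0$.}
\end{equation}
Then $u_0'(R_0)<0$.

Put $s=r^2$ and $J=z\partial_x-x\partial_z$, and let
\[
H=\{z>0\},\qquad Q=\{x>0,\ z>0\},\qquad Q'=\{x>0,\ y>0\}.
\]
Let $\N$ be the set of nonnegative, compactly supported Lipschitz functions $v$ on $\R^3$ that are axisymmetric, even in $z$, and satisfy
\begin{gather}
v_z\le0\quad\text{in }H,\label{N1}\\
Jv\ge0\quad\text{in }Q,\label{N2}\\
v\ \text{is convex in $s$ for each $z$}.\label{N3}
\end{gather}
Condition \eqref{N2} expresses oblateness: on each sphere about the origin, $v$ is nondecreasing from the pole to the equator. By \eqref{N3} and the compact support, $v$ is nonincreasing in $r$. A star is called \emph{nodal} if $h(\rho)\in\N$. For a nodal star, $R$ is the equatorial radius. Axisymmetric functions are also written as functions of $(r,z)$.

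\subsection{The main results}

\begin{theorem}\label{T:main}
Assume \eqref{H1} and \eqref{H2}. There is a compact connected set $\C$ of nodal stars such that
\begin{enumerate}
\item[(i)] $\C$ contains the spherical star, which is its only member with $\Omega=0$;
\item[(ii)] $\kappa$ maps $\C$ onto $[0,1]$. In particular, $\C$ contains a critical star.
\end{enumerate}
Every nodal star has the following properties:
\begin{enumerate}
\item[(iii)] $D=\{r<R,\ |z|<Z(r)\}$, where $Z\in C^2([0,R))$ is positive, $Z'<0$ on $(0,R)$, and $Z(R-)=0$;
\item[(iv)] in $D$, $\rho_r<0$ for $r>0$ and $\rho_z<0$ for $z>0$;
\item[(v)] if $\kappa<1$, then $\nabla u\ne0$ on $\partial D$, which is a $C^2$ surface; if $\kappa=1$, the zeros of $\nabla u$ on $\partial D$ are exactly the points of the equator.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{T:edge}
Assume \eqref{H1}. Every critical nodal star has a sharp equatorial edge: $Z'(r)\to-\tan(\Theta/2)$ as $r\to R$, where
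\[
90^\circ<\Theta<120^\circ.
\]
Moreover, $Z(0)<\frac23R$ and $M<\Omega^2R^3<4M$.
\end{theorem}

\begin{theorem}\label{T:soft}
Assume \eqref{H2}, and \eqref{H1} with $\bar\gamma=2$.
\begin{enumerate}
\item[(i)] For every nodal star there is $\Lambda<1$ such that
\begin{equation}\label{E:stable}
\int_D\int_D\frac{\eta(\x)\eta(\x')}{|\x-\x'|}\,d\x\,d\x'\le\Lambda\int_D\frac{p'(\rho)}{\rho}\,\eta^2\,d\x
\end{equation}
whenever the right side is finite and the real function $\eta$ contains only azimuthal modes $e^{im\theta}$ with $|m|\ge2$.
\item[(ii)] Let $k\ge2$. In the space of all stars invariant under rotation by $2\pi/k$ about the axis, the nodal stars form a compact open set. Hence the entire connected component of the spherical star is compact and consists of nodal stars.
\end{enumerate}
\end{theorem}

The hypotheses of Theorem \ref{T:main} hold, for every $\rho_c$, for the polytropes with $6/5<\gamma<3$ and for white dwarfs, where $p'=A\rho^{2/3}(1+B\rho^{2/3})^{-1/2}$; see \cite{Ch39} for \eqref{H2}. Theorem \ref{T:soft} applies to white dwarfs and to $6/5<\gamma\le2$. For a polytrope with $\gamma\ne4/3$, scaling converts $\C$ into a continuum of stars of any prescribed mass.

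Roche's model has $\Theta=120^\circ$, $Z(0)=\frac23R$ and $\Omega^2R^3=M$. Theorem \ref{T:edge} turns each of these values into a strict bound. Inequality \eqref{E:stable} says that the second variation of the energy is positive on the bar mode and all higher modes, which is the classical criterion of secular stability.

It is not asserted that $\C$ is a simple arc or that the critical star is unique. Theorem \ref{T:soft} does not address the lopsided mode $m=1$.

\subsection{Reduction to a fixed point equation}
The idea is to scale the equatorial radius to $1$ and to use $\kappa$ as the parameter. Let $B$ be the open unit ball, and let $\K$ be the closure in the maximum norm of
\[
\{v\in\N:\ \operatorname{supp}v\subset\overline B,\ v(0)=1\}.
\]
This set is nonempty, closed and convex. Its members satisfy $0\le v\le1$ and \eqref{N3}. For $v\in\K$ put
\[
\Phi=f(v)*|\x|^{-1},\qquad\mu=\int f(v)>0,\qquad g=-\Phi_r(1,0),
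\]
and for $0\le\kappa\le1$ put
\[
V^0=\Phi-\Phi(1,0)-\tfrac12\kappa g(1-r^2),\qquad T^0(\kappa,v)=\frac{(V^0)_+\mathbf 1_B}{V^0(0)}.
\]
Lemma \ref{L:invariance} shows that the nodal stars correspond to the solutions of $v=T^0(\kappa,v)$, with $R=V^0(0)^{-1/2}$.

\subsection{Approximate problems}
The map $T^0$ is not compact. Its denominator tends to zero when $v$ concentrates at the origin, that is, when $R\to\infty$. For $0<\epsilon\le1$ it is therefore replaced by
\begin{equation}\label{E:approx}
V^\epsilon=V^0+\epsilon(1-|\x|^2),\qquad T^\epsilon(\kappa,v)=\frac{(V^\epsilon)_+\mathbf 1_B}{V^\epsilon(0)}.
\end{equation}
The added term is radial, is linear in $s$, and vanishes on $\partial B$.

To a fixed point $v=T^\epsilon(\kappa,v)$ with $0\le\epsilon\le1$ are attached the physical quantities
\begin{equation}\label{E:physical}
R=V^\epsilon(0)^{-1/2},\quad\Omega^2=\kappa g,\quad\rho(\x)=f(v(\x/R)),\quad u(\x)=R^2V^\epsilon(\x/R).
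\end{equation}
The density $\rho$ has mass $M=R^3\mu$ and potential $U=R^2\Phi(\cdot/R)$. One has $u(0)=1$, $\rho=f(u)$ for $|\x|<R$, and
\begin{equation}\label{E:u}
u=U-U(R,0)-\tfrac12\Omega^2(R^2-r^2)+\epsilon(R^2-|\x|^2).
\end{equation}

\section{Invariance and compactness for the approximating operators}

The aim of this section is to show that $T^\epsilon$ maps $[0,1]\times\K$ compactly into $\K$. Only \eqref{H1} is used.

Let $G_H$, $G_Q$ and $G_{Q'}$ be the kernels obtained from $|\x-\x'|^{-1}$ by odd reflection in the planes that bound $H$, $Q$ and $Q'$. They are $4\pi$ times the Dirichlet Green functions, and the same symbols denote the integral operators. With $\bar\x'=(-x',y',z')$,
\begin{equation}\label{E:images}
G_Q(\x,\x')=G_H(\x,\x')-G_H(\x,\bar\x').
\end{equation}
Writing the alternating sum as an integral gives
\[
G_Q(\x,\x')=\frac34\int_{(x-x')^2}^{(x+x')^2}\int_{(z-z')^2}^{(z+z')^2}\bigl(a+b+(y-y')^2\bigr)^{-5/2}db\,da,
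\]
and similarly for the other kernels. Hence, with $d=|\x|+|\x'|$,
\begin{equation}\label{E:kernels}
G_H\ge2zz'd^{-3},\qquad G_Q\ge12xx'zz'd^{-5},\qquad G_{Q'}\ge12xx'yy'd^{-5}.
\end{equation}
The operators $\partial_z$ and $J$ commute with convolution by $|\x|^{-1}$. So if $\rho\in W^{1,1}$ is bounded, compactly supported, axisymmetric and even in $z$, then its potential satisfies
\begin{equation}\label{E:commute}
U_z=G_H[\rho_z]\ \text{ a.e. in }H,\qquad JU=G_Q[J\rho]\ \text{ a.e. in }Q.
\end{equation}

These formulas propagate \eqref{N1} and \eqref{N2}. For \eqref{N3}, each horizontal slice of the star is decomposed into flattened Maclaurin spheroids, a device familiar in galactic dynamics \cite{BT08}.

\begin{lemma}[Potential of a layer]\label{L:layer}
There are $a_*\in(\frac12,1)$ and $c>0$, depending only on $n$, with the following property. Let $\sigma\ge0$ be continuous on $[0,\infty)$, with $\sigma=0$ on $[1,\infty)$ and $\sigma^{1/n}$ convex. Let $W$ and $m$ be the potential and the mass of the surface density $\sigma(r^2)$ on a plane $z=z'$, where $|z'|\le1$. Then $W$ is convex in $s$ for each $z$. On the plane $z=0$, in the sense of distributions,
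\begin{equation}\label{E:layer}
W_{ss}\ge c\,m\,(s-a_*)^{1/2}\qquad\text{for }a_*<s<1.
\end{equation}
\end{lemma}

\begin{proof}
The first step is to write $\sigma$ as a positive superposition of the functions $(a-s)_+^{1/2}$ with $0<a\le1$. Assume $\sigma\not\equiv0$, and let $[0,b]$ be its support. Since $2n>1$, the function $w=\sigma^2$ is convex. It is strictly decreasing on $[0,b]$, and its inverse $S$ is convex and decreasing. For $0<s<b$ let
\[
A(s)=\int_s^b\frac{|\sigma'(t)|}{\sqrt{t-s}}\,dt.
\]
The substitution $\sigma(t)=\xi\sigma(s)$ gives
\[
A(s)=\int_0^1\Bigl(\int_{\xi^2}^1\bigl|S'(\tau w(s))\bigr|\,d\tau\Bigr)^{-1/2}d\xi.
\]
Both $|S'|$ and $w$ are nonincreasing, so $A$ is nonincreasing. Let $a(\ell)$ be the length of the interval $\{A>\ell\}$. The function $\sigma$ is absolutely continuous, and Tonelli's theorem yields
\begin{equation}\label{E:Abel}
\sigma(s)=\frac1\pi\int_s^b\frac{A(t)}{\sqrt{t-s}}\,dt=\frac2\pi\int_0^\infty(a(\ell)-s)_+^{1/2}\,d\ell.
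\end{equation}

The disc with density $(a-r^2)_+^{1/2}$ has mass $m_a=\frac{2\pi}3a^{3/2}$. The classical formula for a homogeneous ellipsoid \cite[Chapter 3]{Ch69} gives, in the flat limit, its potential
\[
W^a=\frac{3m_a}4\int_0^\infty\Bigl(1-\frac{s}{a+\tau}-\frac{(z-z')^2}{\tau}\Bigr)_+\frac{d\tau}{(a+\tau)\sqrt\tau}.
\]
The integrand is convex in $s$. Hence $W$ is convex in $s$.

Now let $z=0$ and $a<s<1$. Let $\lambda>0$ solve $s/(a+\lambda)+z'^2/\lambda=1$. Then $s-a\le\lambda\le2$, and implicit differentiation gives $\lambda_s\ge\lambda/(a+\lambda)$. Therefore
\begin{equation}\label{E:disc}
W^a_{ss}=\frac{3m_a}4\,\frac{\lambda_s}{(a+\lambda)^2\sqrt\lambda}\ge\frac{m_a}{36}\sqrt{s-a}.
\end{equation}

It remains to show that a fixed share of the mass in \eqref{E:Abel} belongs to discs with $a$ bounded away from $1$. By convexity of $\sigma^{1/n}$, the ratio $\sigma(s)/(1-s)^n$ is nonincreasing. So the mean of $s$ with respect to $\sigma\,ds$ is at most its mean with respect to $(1-s)^nds$, which is $1/(n+2)$. For the disc with parameter $a$, the mean of $s$ is $2a/5$. Thus the mass-weighted mean of $a$ in \eqref{E:Abel} is at most
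\[
\bar a=\frac5{2n+4}<1.
\]
Put $a_*=(1+\bar a)/2$. By Markov's inequality, the discs with $a\le a_*$ carry mass at least $(1-\bar a/a_*)m$. Applying \eqref{E:disc} to these discs and convexity to the others proves \eqref{E:layer}.
\end{proof}

\begin{lemma}[Nodal properties of the potential]\label{L:potential}
For $v\in\K$, the potential $\Phi$ satisfies \eqref{N1}--\eqref{N3}, and
\begin{equation}\label{E:upper}
g>0,\qquad\Phi(1,0)+\tfrac14g\le2\mu.
\end{equation}
The function $E(r)=\Phi(r,0)-\Phi(1,0)-\frac12g(1-r^2)$ satisfies
\begin{equation}\label{E:gap}
E>0\ \text{ on }[0,1),\qquad E\ge c_0\mu\ \text{ on }[0,\tfrac12],
\end{equation}
where $c_0>0$ depends only on $n$.
\end{lemma}

\begin{proof}
The potential, as an element of $C^1(\R^3)$, depends continuously on the density in $L^\infty(B)$. In proving \eqref{N1} and \eqref{N2}, one may therefore assume that $v\in\N$ and replace $f$ by a nondecreasing Lipschitz function that vanishes at $0$. Both inequalities then follow from \eqref{E:commute} and \eqref{E:kernels}.

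Each horizontal slice of $f(v)$ satisfies the hypotheses of Lemma \ref{L:layer}, since $f^{1/n}$ is convex and nondecreasing. Integration over the slices gives \eqref{N3}, and also $\Phi_{ss}\ge c\mu(s-a_*)^{1/2}$ for $z=0$ and $a_*<s<1$. As a function of $s$, $E$ is the excess of $\Phi(\cdot,0)$ over its tangent line at $s=1$. This proves \eqref{E:gap}.

The function $\Phi(\cdot,0)$ is positive and convex in $s$, and it tends to zero at infinity. Hence $g>0$. Finally, average the inequality $E\ge0$ over the unit disc in $\{z=0\}$. The integral of $|\x-\x'|^{-1}$ over this disc is at most $2\pi$ for every $\x'$, so the average of $\Phi$ is at most $2\mu$. This gives \eqref{E:upper}.
\end{proof}

\begin{lemma}[Invariance]\label{L:invariance}
For $0\le\epsilon\le1$, $T^\epsilon$ maps $[0,1]\times\K$ into $\K\cap\N$, and it is jointly continuous in $(\epsilon,\kappa,v)$. With a constant $C$ depending only on $\rho_c$,
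\begin{equation}\label{E:Lip}
c_0\mu+\epsilon\le V^\epsilon(0)\le C,\qquad\operatorname{Lip}T^\epsilon(\kappa,v)\le C/V^\epsilon(0).
\end{equation}
Formula \eqref{E:physical} maps the fixed points of $T^0$ continuously onto the set of nodal stars, and the parameter $\kappa$ agrees with \eqref{D:kappa}.
\end{lemma}

\begin{proof}
Since $\kappa\le1$,
\begin{equation}\label{E:plane}
V^\epsilon(r,0)\ge E(r)+\epsilon(1-r^2)\qquad\text{for }0\le r\le1.
\end{equation}
Also, $v\mapsto\Phi$ is bounded and continuous from $\K$ to $C^1$. This gives the first part of \eqref{E:Lip}.

The function $V^\epsilon$ satisfies \eqref{N1}--\eqref{N3}, because $\Phi$ does and $J(r^2/2)=xz$. It vanishes on the equator of $\partial B$, so $V^\epsilon\le0$ on $\partial B$ by \eqref{N2}. Hence $(V^\epsilon)_+\mathbf 1_B$ is Lipschitz with constant at most $C$, and it satisfies \eqref{N1} and \eqref{N2}. For fixed $z$ it is nonnegative and convex on $0\le s\le1-z^2$, and it vanishes at the right endpoint. Its extension by zero is therefore convex. Thus $T^\epsilon(\kappa,v)\in\K\cap\N$, and continuity is clear.

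A fixed point of $T^0$ gives a solution of \eqref{E:main}, by \eqref{E:u}. Its positivity set is star-shaped, and has equatorial radius $R$ by \eqref{E:plane} and \eqref{E:gap}. Since $|U_r(R,0)|=Rg$, \eqref{D:kappa} holds.

Conversely, given a nodal star, let $v=h(\rho(R\,\cdot))\in\K$. Since $u(R,0)=0$ and $u_r(R,0)\le0$, the number $\kappa$ in \eqref{D:kappa} lies in $[0,1]$, and $u=R^2V^0(\cdot/R)$. The positivity sets of $v$ and of $T^0(\kappa,v)$ are both components of $\{V^0>0\}$ that contain the origin. They coincide, and so $v=T^0(\kappa,v)$.
\end{proof}

\section{Existence theory for rigidly rotating stars}

A continuum is first obtained for each approximate problem. The radius is then bounded independently of $\epsilon$, which permits passage to the limit.

\subsection{Continua for the approximate problems}
The Leray--Schauder continuation theorem is used in Browder's form \cite{Bro60}. Let $\K$ be a nonempty closed convex subset of a Banach space, and let $T:[0,1]\times\K\to\K$ be continuous with relatively compact range. Then the set $\{(\kappa,v):v=T(\kappa,v)\}$ contains a compact connected subset that meets both $\kappa=0$ and $\kappa=1$.

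\begin{proposition}\label{P:approx}
For each $0<\epsilon\le1$ there is a compact connected set $\C^\epsilon$ of fixed points $(\kappa,v)$ of $T^\epsilon$ that meets both $\kappa=0$ and $\kappa=1$.
\end{proposition}

\begin{proof}
By \eqref{E:Lip}, the functions in the range of $T^\epsilon$ have Lipschitz constant at most $C/\epsilon$. The range is thus relatively compact, and the theorem applies.
\end{proof}

\subsection{Global existence of rigidly rotating stars}
In the next two lemmas, a fixed point of $T^\epsilon$ with $0\le\epsilon\le1$ is written in the variables \eqref{E:physical}.

Its density lies in $W^{1,1}$. Indeed, the Lipschitz functions $(\rho-\delta)_+$ rise and fall once along each line parallel to a coordinate axis, so their gradients are bounded in $L^1$, and monotone convergence applies as $\delta\to0$. Moreover, $\nabla\rho=f'(u)\nabla u$ in $D$ and $\nabla\rho=0$ a.e. outside $D$. In particular, \eqref{E:commute} holds.

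\begin{lemma}[Departure from sphericity]\label{L:sphere}
Every fixed point satisfies
\begin{equation}\label{E:sphere}
2\int_Q\int_QG_H(\x,\bar\x')\,J\rho(\x)\,|\rho_z(\x')|\,d\x\,d\x'\le\Omega^2RM.
\end{equation}
\end{lemma}

\begin{proof}
Let $\alpha=J\rho$ and $\beta=-\rho_z$, which are nonnegative in $Q$. Since $\nabla\rho$ is parallel to $\nabla u$, one has $-\alpha u_z=\beta Ju$. By \eqref{E:u} and \eqref{E:commute},
\[
-u_z=G_H[\beta]+2\epsilon z,\qquad Ju=G_Q[\alpha]+\Omega^2xz\qquad\text{in }Q.
\]
Integrate over $Q$, drop the nonnegative term containing $\epsilon$, and use the symmetry of $G_Q$. All the integrals are finite because $U\in C^1$, and the result is
\[
\int_Q\alpha\,\bigl(G_H[\beta]-G_Q[\beta]\bigr)\le\Omega^2\int_Qxz\beta=\Omega^2\int_Qx\rho\le\Omega^2RM.
\]
Since $\beta$ is even in $x$, \eqref{E:images} identifies the left side with that of \eqref{E:sphere}.
\end{proof}

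\begin{lemma}[Uniform bound for the radius]\label{L:radius}
Assume \eqref{H1} and \eqref{H2}. There is $R_*$ such that $R\le R_*$ for all fixed points of $T^\epsilon$ with $0\le\epsilon\le1$ and $0\le\kappa\le1$.
\end{lemma}

\begin{proof}
Suppose that $R\to\infty$ along a sequence of fixed points. The index is suppressed. Put $b=M/R=R^2\mu$. By \eqref{E:Lip} and \eqref{E:upper},
\begin{equation}\label{E:b}
c_0b+\epsilon R^2\le1,\qquad U(R,0)+\tfrac14\Omega^2R^2\le2b.
\end{equation}
By \eqref{E:plane} and \eqref{E:gap},
\begin{equation}\label{E:equator}
u(r,0)\ge0\ \text{ for }r\le R,\qquad u(r,0)\ge c_0b\ \text{ for }r\le R/2.
\end{equation}
Thus $b$ is bounded, while $\Omega\to0$ and $\epsilon\to0$. Evaluating \eqref{E:u} at the origin gives
\begin{equation}\label{E:U0}
0\le U\le U(0)=\int\frac{\rho}{|\x|}\,d\x\le1+4b\le C.
\end{equation}
Since $\Delta U$ is also bounded, so is $\nabla U$. Hence $u$, $\nabla u$ and $\Delta u$ are uniformly bounded in $\{|\x|<R\}$.

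The first claim is that $b\to0$. Otherwise \eqref{E:equator} and the gradient bound give, along a subsequence, some $\delta>0$ such that $u\ge\delta$ on $\{r\le R/2,\ |z|\le\delta\}$. The contribution of this slab to $U(0)$ tends to infinity, contrary to \eqref{E:U0}. It follows that
\begin{equation}\label{E:small}
\Omega^2RM=\Omega^2R^2b\le8b^2\to0.
\end{equation}

Next, by elliptic estimates, a subsequence of $u$ converges in $C^1_{\rm loc}(\R^3)$ to a function $u_\infty$ with
\[
-\Delta u_\infty=4\pi f(u_\infty),\qquad u_\infty(0)=1,\qquad u_\infty\ge0\ \text{ on }\{z=0\}.
\]
Let $\rho_\infty=f(u_\infty)$. On $\{u_\infty>0\}$, the gradients $\nabla\rho$ converge locally uniformly to $\nabla\rho_\infty$. The kernel in \eqref{E:sphere} is strictly positive. By \eqref{E:small} and Fatou's lemma, either $\partial_z\rho_\infty$ or $J\rho_\infty$ vanishes identically on $\{u_\infty>0\}$.

In the first case $\rho_\infty$ is independent of $z$. Then $\int\rho_\infty/|\x|=\infty$, contrary to \eqref{E:U0}. In the second case $\rho_\infty$ is radial. Uniqueness for the radial equation then gives $u_\infty=u_0$ for $|\x|\le R_0$. Since $u_0(R_0)=0$ and $u_0'(R_0)<0$, the $C^1$ function $u_\infty$ takes negative values on $\{z=0\}$. This is again a contradiction.
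\end{proof}

\begin{theorem}[Global continuum]\label{T:global}
Assume \eqref{H1} and \eqref{H2}. The set of nodal stars is compact, and its only member with $\kappa=0$ is the spherical star. It contains a compact connected subset on which $\kappa$ takes every value in $[0,1]$.
\end{theorem}

\begin{proof}
By Lemma \ref{L:radius} and \eqref{E:Lip}, every fixed point of every $T^\epsilon$ has Lipschitz constant at most $CR_*^2$. All of them therefore lie in one compact subset of $[0,1]\times\K$. The fixed points of $T^0$ form a closed set, so the set of nodal stars is compact by Lemma \ref{L:invariance}.

In a compact metric space, any sequence of continua has a subsequence that converges in the Hausdorff metric to a continuum \cite{Why58}. Apply this to $\C^\epsilon$ as $\epsilon\to0$. The limit meets $\kappa=0$ and $\kappa=1$, and by joint continuity it consists of fixed points of $T^0$. Its image under \eqref{E:physical} is the required set.

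If $\kappa=0$, then $\Omega=0$. Since $\rho_z\not\equiv0$, \eqref{E:sphere} forces $J\r\!\!\phantom{o}\rho=0$. So $\rho$ is radial, and the star is the spherical one.
\end{proof}

\section{Properties of rigidly rotating stars}

The shape of a nodal star is examined first, and then its rigidity when the gas is soft. The main theorems follow.

\subsection{The surface and its edge}

\begin{lemma}[The surface]\label{L:surface}
Every nodal star has properties {\rm(iii)--(v)} of Theorem \ref{T:main}. Moreover, $u_r<0$ on $\overline D\cap\{0<r<R\}$.
\end{lemma}

\begin{proof}
By \eqref{E:commute} and \eqref{E:kernels}, $u_z=U_z<0$ throughout $H$. Also $u(r,0)>0$ for $r<R$, and $u\le0$ on $\{|\x|=R\}$. So $D$ has the form in (iii), and $Z\in C^2$ by the implicit function theorem. Since $u(R,z)<0$ for $z\ne0$, one has $Z(R-)=0$.

If $(r,z)\in\overline D$ and $0<r<R$, then $u(r,z)\ge0\ge u(R,z)$, and at least one of these inequalities is strict. Convexity in $s$ gives $u_r(r,z)<0$. This proves (iv) and $Z'<0$. Finally, $u_r(R,0)=-(1-\kappa)|U_r(R,0)|$, which gives (v).
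\end{proof}

\begin{lemma}[The edge]\label{L:edge}
For a critical nodal star, put $\nu=-U_{zz}(R,0)$. Then $\nu>\Omega^2>0$ and
\[
\lim_{r\to R}Z'(r)=-\bigl(1+2\Omega^2/\nu\bigr)^{1/2}.
\]
\end{lemma}

\begin{proof}
In $D\cap Q$ one has $J\rho=f'(u)(JU+\Omega^2xz)>0$. By \eqref{E:commute} and \eqref{E:kernels}, the quantity
\[
\frac{JU}{xz}=\frac{U_r}r-\frac{U_z}z
\]
has a positive lower bound on bounded subsets of $Q$. Let $r=R$ and $z\to0$. Since $U_r(R,0)=-\Omega^2R$, this gives $\nu>\Omega^2$.

The density vanishes on the equator, so $U_{rr}+U_r/R+U_{zz}=0$ there. Hence, at $(R,0)$,
\[
u=0,\quad\nabla u=0,\quad u_{rr}=\nu+2\Omega^2,\quad u_{rz}=0,\quad u_{zz}=-\nu.
\]
Taylor's formula applied to $u(r,Z(r))=0$ shows that $Z(r)/(R-r)\to(1+2\Omega^2/\nu)^{1/2}$. Inserting this in the first order expansions of $u_r$ and $u_z$ gives the limit of $Z'=-u_r/u_z$.
\end{proof}

\begin{lemma}[Comparison with Roche's model]\label{L:Roche}
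A critical nodal star satisfies $M<\Omega^2R^3<4M$ and $Z(0)<\frac23R$.
\end{lemma}

\begin{proof}
By the preceding proof, $JU>0$ in $Q$. So on each sphere $|\x|=t$, the potential increases strictly from the pole to the equator. Its mean over the sphere is at most $M/t$, with equality for $t\ge R$. Hence
\begin{equation}\label{E:means}
U(R,0)>M/R,\qquad U(0,Z(0))<M/Z(0).
\end{equation}
Together with \eqref{E:upper}, the first inequality gives $\Omega^2R^3<4M$.

For $|\x|>R$ consider
\[
\Pi=-2\x\cdot\nabla U-U=\int\frac{|\x|^2-|\x'|^2}{|\x-\x'|^3}\,\rho(\x')\,d\x'.
\]
The kernel is invariant under simultaneous rotations, so $J\Pi$ is the same integral of $J\rho$. The odd reflection of $|\x-\x'|^{-3}$ on $Q$ is positive, by the computation that gave \eqref{E:kernels}. Hence $J\Pi\ge0$ in $Q\cap\{|\x|>R\}$, and $\Pi(t,0)$ is at least the mean of $\Pi$ over $|\x|=t$, which is $M/t$. Letting $t\to R$ gives
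\[
2\Omega^2R^2\ge U(R,0)+M/R>2M/R.
\]
Finally, $u$ vanishes at the pole and on the equator. Therefore
\[
U(0,Z(0))=U(R,0)+\tfrac12\Omega^2R^2>\frac{3M}{2R},
\]
and \eqref{E:means} gives $Z(0)<\frac23R$.
\end{proof}

\subsection{Absence of bars and rings}
In this subsection $\bar\gamma=2$. Thus $f$ is convex, and the density of every star is Lipschitz. For any star let $q=f'(u)\mathbf 1_D$. This function is bounded, it is positive in $D$, and $\nabla\rho=q\nabla u$ a.e.

Let $K$ be the operator on $L^2(\R^3)$ with kernel
\[
q(\x)^{1/2}\,|\x-\x'|^{-1}\,q(\x')^{1/2}.
\]
Define $K_H$, $K_Q$ and $K_{Q'}$ in the same way from $G_H$, $G_Q$ and $G_{Q'}$. These are self-adjoint Hilbert--Schmidt operators with nonnegative kernels. Two standard facts about such an operator $L$ will be used.
\begin{enumerate}
\item[(a)] If $e\ge0$ is in $L^2$ and $Le<e$ a.e. where $q>0$, then $\|L\|<1$. This follows by pairing with a nonnegative eigenfunction for $\|L\|$.
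\item[(b)] If $\|L\|<1$ and $e\ge Le$, then $e\ge0$. This follows from the Neumann series.
\end{enumerate}
For an axisymmetric function, $u_{xy}=4xy\,u_{ss}$. Convexity in $s$ is thus a sign condition in $Q'$, and this links it to the bar mode.

\begin{lemma}[Convexity and the bar mode]\label{L:bar}
Every nodal star has $\|K_{Q'}\|<1$. Conversely, if an axisymmetric star has $\|K_{Q'}\|<1$, then $h(\rho)$ satisfies \eqref{N3}.
\end{lemma}

\begin{proof}
Consider any axisymmetric star, and let $\chi=u_{xy}=U_{xy}$. Let $f_\delta$ be the mollification of $f(\cdot-2\delta)$ at scale $\delta$. It is smooth and convex, and it vanishes on $(-\infty,\delta]$. Then $\rho_\delta=f_\delta(u)\mathbf 1_D$ is $C^2$ with compact support, and
\[
(\rho_\delta)_{xy}=q_\delta\chi+\zeta_\delta,\qquad q_\delta=f_\delta'(u)\mathbf 1_D,\qquad\zeta_\delta=f_\delta''(u)u_xu_y\mathbf 1_D.
\]
These functions $q_\delta\chi$ and $\zeta_\delta$ are odd in $x$ and in $y$. Moreover $\zeta_\delta\ge0$ in $Q'$, since $u_xu_y=xy\,u_r^2/r^2$. Take potentials and let $\delta\to0$ in the sense of distributions. Since $q_\delta\to q$ boundedly, \eqref{E:kernels} gives
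\begin{equation}\label{E:chi}
\chi-G_{Q'}[q\chi]\ge\frac{12\,I\,xy}{(|\x|+R)^5}\ \text{ in }Q',\qquad I=\liminf_{\delta\to0}\int_{Q'}xy\,\zeta_\delta\ge0.
\end{equation}

Suppose that the star is nodal, so that $\chi\ge0$ in $Q'$. Choose $t>0$ with $[t,2t]^3\subset D$. By Lemma \ref{L:surface}, $u_x\le0$ and $u_y\le-c<0$ on the compact set $\overline D\cap\{x,y,z\ge t\}$. For $y,z\in[t,2t]$ it follows that
\[
\int_t^\infty\zeta_\delta\,dx=\int_t^\infty(q_\delta)_x\,u_y\,dx\ge c\,q_\delta(t,y,z).
\]
Hence $I>0$. By \eqref{E:chi}, fact (a) applies to $e=q^{1/2}\chi$ and gives $\|K_{Q'}\|<1$.

Conversely, suppose that $\|K_{Q'}\|<1$. By \eqref{E:chi} and (b), $q\chi\ge0$ in $Q'$. Then \eqref{E:chi} gives $\chi\ge0$ in all of $Q'$, so $u$ is convex in $s$. For fixed $z$, a bounded component of $\{s\ge0:u>0\}$ must therefore have the form $[0,a)$. The slice of $D$ is thus empty or of this form, and $h(\rho)=u\mathbf 1_D$ is convex in $s$.
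\end{proof}

Let $\mathcal H\subset L^2(\R^3)$ be the closed subspace of functions that contain only azimuthal modes with $|m|\ge2$.

\begin{lemma}[Higher modes]\label{L:modes}
For a nodal star, $\langle Ke,e\rangle\le\|K_{Q'}\|\,\|e\|^2$ for all $e\in\mathcal H$.
\end{lemma}

\begin{proof}
The operator $K$ commutes with rotations about the axis and with reflections in planes through it. It is therefore enough to treat $e=e_0(r,z)\sin m\theta$ with $m\ge2$. The potential of $q^{1/2}e$ has the same angular factor and decays at infinity. In the wedge $S=\{0<\theta<\pi/m\}$ it is thus the Dirichlet Green potential of $q^{1/2}e$. Since $S\subset Q'$, the corresponding kernel lies between $0$ and $G_{Q'}$. Hence
\[
\langle Ke,e\rangle\le2m\bigl\langle K_{Q'}(|e|\mathbf 1_S),\,|e|\mathbf 1_S\bigr\rangle\le\|K_{Q'}\|\,\|e\|^2.\qedhere
\]
\end{proof}

\begin{lemma}[Persistence of the nodal properties]\label{L:open}
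Let $k\ge2$. If stars $(\rho_j,\Omega_j)$ invariant under rotation by $2\pi/k$ converge to a nodal star $(\rho,\Omega)$, then they are nodal for large $j$.
\end{lemma}

\begin{proof}
Clearly $u_j\to u$ locally uniformly, and $q_j\to q$ pointwise in $D$. If $\x\notin D$ lies in $D_j$ for infinitely many $j$, then $u(\x)=\lim h(\rho_j(\x))=0$. The set $\{u=0\}$ is null, because $u_z\ne0$ for $z\ne0$. Hence $q_j\to q$ a.e., boundedly and with uniformly bounded supports. Consequently the operators $K^j$, $K^j_H$, $K^j_Q$ and $K^j_{Q'}$ of the $j$th star converge in norm to those of the limit.

\emph{Axisymmetry.} The function $e_j=q_j^{1/2}\partial_\theta u_j$ satisfies $K^je_j=e_j$. By the $k$-fold symmetry, $q_j^{1/2}e_j=\partial_\theta\rho_j\in\mathcal H$. Suppose that $e_j\ne0$ along a subsequence. By compactness, a further subsequence of $e_j/\|e_j\|$ converges to a unit vector $e$ with $Ke=e$ and $q^{1/2}e\in\mathcal H$. Since $q$ is axisymmetric and $e$ vanishes outside $D$, also $e\in\mathcal H$. This contradicts Lemmas \ref{L:bar} and \ref{L:modes}. So $\rho_j$ is axisymmetric for large $j$.

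\emph{Property \eqref{N1}.} The function $e_*=-q^{1/2}u_z$ is positive in $D\cap H$, and $K_He_*=e_*$ by \eqref{E:commute}. The kernel of $K_H$ is strictly positive on $(D\cap H)^2$. By the Perron--Frobenius theorem, $1$ is the largest eigenvalue of $K_H$ and it is simple. For large $j$, the second eigenvalue of $K_H^j$ is then less than $1$. But $q_j^{1/2}\partial_zu_j\ne0$ is an eigenfunction of $K^j_H$ with eigenvalue $1$. It is therefore the principal one, and $\partial_z\rho_j$ has one sign in $H$. Since $\rho_j\ge0$ has compact support, $\partial_z\rho_j\le0$ there.

\emph{Property \eqref{N2}.} By \eqref{E:images}, $K_Qe_*<K_He_*=e_*$ in $D\cap Q$. So $\|K_Q\|<1$ by (a), and $\|K_Q^j\|<1$ for large $j$. Since $Ju_j=G_Q[q_jJu_j]+\Omega_j^2xz$, fact (b) gives $Ju_j\ge0$ in $D_j\cap Q$.

\emph{Property \eqref{N3}.} By Lemma \ref{L:bar}, $\|K_{Q'}\|<1$. Hence $\|K^j_{Q'}\|<1$ for large $j$, and the converse part of that lemma applies.
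\end{proof}

\subsection{Proof of the main results}

\begin{proof}[Proof of Theorem \ref{T:main}]
Theorem \ref{T:global} provides $\C$ and gives (i) and (ii). Lemma \ref{L:surface} gives (iii)--(v).
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:edge}]
By Lemma \ref{L:edge}, $\tan^2(\Theta/2)=1+2\Omega^2/\nu$ lies strictly between $1$ and $3$. That is, $90^\circ<\Theta<120^\circ$. The remaining inequalities are those of Lemma \ref{L:Roche}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:soft}]
In $D$ one has $1/q=p'(\rho)/\rho$. Part (i) follows from Lemmas \ref{L:bar} and \ref{L:modes}, with $e=q^{-1/2}\eta\mathbf 1_D$ and $\Lambda=\|K_{Q'}\|$.

The set of nodal stars is compact by Theorem \ref{T:global} and open by Lemma \ref{L:open}. It therefore contains the connected component of each of its members, which proves (ii).
\end{proof}

\end{document}
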